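\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\begin{document}
\title{A Diffusive Upper Bound in Quasi-Periodic Quantum Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ with an arbitrary real-analytic one-frequency
potential and a frequency of Roth type. We prove that the singular part of a wavepacket
spreads at most diffusively. The bound includes all critical energies and mobility edges,
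and it needs no time average.

As a consequence, for almost every phase the transport exponent of the second moment is
either equal to one or at most one half. No exponent between diffusive and ballistic
motion occurs in this class.

The bound is attained by the critical almost Mathieu operator, where it was recently
proved by means of a gauge transformation special to that model. We replace this
transformation by a Bessel inequality for Bloch waves at complex phases.
\end{abstract}

\maketitle

\section{Introduction}

A quantum particle on $\Z$ with Hamiltonian $H$ evolves according to
$\psi(t)=e^{-itH}\psi(0)$. When $\psi(0)$ is localized, one wants to know how far the
particle has traveled by time $t$. If the root mean square distance behaves like
$t^\beta$, the motion is called ballistic for $\beta=1$ and diffusive for $\beta=1/2$.
Periodic potentials give $\beta=1$ and independent random potentials give $\beta=0$.
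Quasi-periodic potentials are the natural place to look for the values in between.

Lower bounds on $\beta$ follow from continuity properties of spectral measures
\cite{G,L}. Upper bounds require control of the whole wavepacket. Killip, Kiselev, and
Last \cite{KKL} controlled its slow part. Damanik and Tcheremchantsev \cite{DT} then found
a general method based on transfer matrices at complex energies. They obtained $\beta<1$
for the strongly coupled Fibonacci operator, and $\beta=0$ for trigonometric polynomials
with uniformly positive Lyapunov exponent and typical frequency. Their paper ends with the
problem of bounding the exponents of the critical almost Mathieu operator.

Avila's global theory \cite{A1} shows that this problem belongs to analytic potentials in
general. It divides the spectrum into subcritical, critical, and supercritical energies.
The subcritical ones carry absolutely continuous spectrum \cite{A2}, and hence ballistic
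motion. Where the Lyapunov exponent is bounded away from zero, the motion is slower than
any power of $t$ for Diophantine frequencies \cite{DT,JP}. What remains are the critical
energies, among them the mobility edges, and the nearby supercritical energies, at which
the localization length diverges.

In this regime a sharp result is known for the critical almost Mathieu operator. Li and
You \cite{LY} recently proved that its phase-averaged second moment is $t^{1+o(1)}$ for
almost every frequency. Their upper bound uses the chiral gauge \cite{BJK}, which turns
the operator into a Jacobi matrix with arbitrarily weak bonds. That gauge, its relatives
for extended Harper operators \cite{BJK2}, and the sum rule of Last and Wilkinson
\cite{LW} are algebraic features of particular models. For a general analytic potential
we know of no bound $\beta<1$ near critical energies in the literature.

The purpose of this paper is to show that the diffusive bound holds for every analytic
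potential. We assume no symmetry, no duality, and no condition on the coupling or the
acceleration.

\section{Description of the Results and Outline of the Proof}

Let $\T=\R/\Z$, let $V:\T\to\R$ be real-analytic, and consider on $\ell^2(\Z)$
$$
[H_\theta u](n)=u(n+1)+u(n-1)+V(\theta+n\alpha)u(n).
$$
Throughout, $\alpha$ is of \textit{Roth type}: for every $\e>0$, the distance from
$k\alpha$ to $\Z$ obeys $\|k\alpha\|\ge c_\e|k|^{-1-\e}$ for $k\ne0$. Almost every number
has this property, and so does every algebraic irrational.

For complex $z$, and $\theta$ near the real axis, define the transfer matrices
$$
A_k(z,\theta)=A(z,\theta+(k-1)\alpha)\cdots A(z,\theta),\qquad
A(z,\theta)=\begin{pmatrix}z-V(\theta)&-1\\1&0\end{pmatrix},
$$
and the Lyapunov exponents
$$
L(z,y)=\inf_{k\ge1}\frac1k\int_\T\log\|A_k(z,x+iy)\|\,dx,\qquad L(z)=L(z,0).
$$
Note that $L(\bar z,y)=L(z,-y)$. We call $(z,y)$ \textit{hyperbolic} if the cocycle
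$A(z,\cdot+iy)$ is uniformly hyperbolic. The spectrum $\Sigma$ of $H_\theta$ consists of
the $E$ for which $(E,0)$ is not hyperbolic. An energy $E\in\Sigma$ is
\textit{subcritical} if $L(E,y)=0$ for all small $y$. We use three theorems of Avila, the
last one only to interpret our bounds and in Theorem~\ref{dich}.
\begin{itemize}
\item[(A1)] The convex function $L(z,\cdot)$ is piecewise affine with slopes in
$2\pi\Z$ \cite{A1}.
\item[(A2)] $(z,y)$ is hyperbolic if and only if $L(z,y)>0$ and $L(z,\cdot)$ is affine
near $y$ \cite{A1}.
\item[(A3)] The subcritical energies form a relatively open subset of $\Sigma$, on which
$H_\theta$ is purely absolutely continuous for almost every $\theta$ \cite{A1,A2}.
\end{itemize}
Let $\Sigma_*$ consist of the other energies in $\Sigma$, that is, the critical ones
($L=0$) and the supercritical ones ($L>0$). By (A1) and (A2),
\begin{equation}\label{acc}
L(E,y)\ge L(E)+2\pi|y|\qquad\text{for }E\in\Sigma_*.
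\end{equation}
Write $P_\theta=\chi_{\Sigma_*}(H_\theta)$. If $X$ is the position operator, the
\textit{displacement} at time $t$ is the bounded operator
$\Delta_\theta(t)=e^{itH_\theta}Xe^{-itH_\theta}-X$. Our main result is the following.

\begin{theorem}\label{main}
For every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{diff}
\int_\T\|\Delta_\theta(t)P_\theta\delta_0\|^2\,d\theta\le C_\e t^{1+\e}
\qquad\text{for }t\ge1.
\end{equation}
Moreover, for almost every $\theta$, we have
$\|\Delta_\theta(t)P_\theta\psi\|=O(t^{1/2+\e})$ for every finitely supported $\psi$ and
every $\e>0$.
\end{theorem}

\noindent\textit{Remarks.} (a) For almost every $\theta$, $P_\theta$ is the projection
onto the singular subspace. This follows from (A3) and the Ishii--Pastur theorem, since
$L>0$ Lebesgue almost everywhere on $\Sigma_*$ (see Corollary~\ref{small}).\\[1mm]
(b) The power of $t$ is optimal. For $V(\theta)=2\cos2\pi\theta$ we have $P_\theta=1$, and
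the left side of \eqref{diff} is $t^{1+o(1)}$ for almost every $\alpha$ \cite{LY}.\\[1mm]
(c) Some arithmetic condition is necessary. For the same potential and sufficiently
Liouville $\alpha$, the motion is almost ballistic along a sequence of times \cite{JZ,L}.

\medskip

As in \cite{DT}, the \textit{transport exponents} $\beta^+_\theta(p)$ and
$\beta^-_\theta(p)$ are the upper and lower limits, as $T\to\infty$, of
$$
\frac{1}{p\log T}\log\left(\frac2T\int_0^\infty e^{-2t/T}\sum_n|n|^p
|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|^2\,dt\right).
$$

\begin{theorem}\label{dich}
One of the following holds.\\
{\rm (a)} For almost every $\theta$, $H_\theta$ has some absolutely continuous spectrum and
$\beta_\theta^\pm(p)=1$ for every $p>0$.\\
{\rm (b)} For almost every $\theta$, $H_\theta$ has purely singular spectrum and
$$
\beta^+_\theta(p)\le\max\left\{\tfrac12,\,1-\tfrac1p\right\}\qquad\text{for every }p>0.
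$$
In particular, for almost every $\theta$, $\beta^\pm_\theta(2)\notin(\frac12,1)$.
\end{theorem}

No such gap is expected for discontinuous potentials. The numerically observed exponents
of the Fibonacci operator sweep out $(0,1)$ as the coupling varies \cite{AH}.

Both theorems follow from a bound on the set of energies at which solutions grow slowly.
Let $\Omega(n,k)=\Omega(n,k;z,\theta)$ be the solution in $n$ of $H_\theta u=zu$ with
$u(k)=0$ and $u(k+1)=1$. For an interval $I\subset\Z$, let $\|\Omega\|_I$ be the
Hilbert--Schmidt norm of its restriction to $I\times I$. For $m\ge2$, put
$$
R_m(z)=\max_{\theta\in\T}\|\Omega(z,\theta)\|_{[0,m)},\qquad
r_m(z)=\min_{\theta\in\T}\|\Omega(z,\theta)\|_{[0,m)}.
$$
Following \cite{JL,KKL}, one should think of $R_m(E)$ as the time needed to travel a
distance $m$ at energy $E$. Define the set of \textit{conducting energies} by
$$
\cC(n,T)=\{E\in\Sigma_*:R_n(E)\le T\}.
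$$
We write $\cE[\ell]$ for the closed $\ell$-neighborhood of $\cE\subset\R$, and $|\cdot|$
for Lebesgue measure.

\begin{theorem}\label{cover}
For every $\e>0$ there is $C_\e$ such that, for all $n,T\ge2$,
$$
\big|\cC(n,T)[1/T]\big|\le C_\e\,T^\e/n.
$$
\end{theorem}

This is an analog, for all analytic potentials, of the upper bound in Thouless' law that
the total bandwidth of the Harper model with period $n$ is of order $1/n$ \cite{Th,LW}. It
also shows that long localization lengths are rare.

\begin{coro}\label{small}
For $0<\delta<1$, we have $|\{E\in\Sigma_*:L(E)\le\delta\}|\le C_\e\delta^{1-\e}$.
\end{coro}

Here is the idea behind Theorem~\ref{cover}. On a line $\Im\theta=y$ where $L(E,\cdot)$
has slope $2\pi\omega>0$, the solutions are Bloch waves with a quadratic phase
$e^{\mp\pi i\omega\alpha n^2}$. We test $\Omega$ on $n$ sites against two vectors with
the opposite phases and norms of order $\sqrt n$, and average over real $\theta$. A shift
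of the contour shows that the result is of order $n^2$. On the other hand, a Bessel
inequality bounds its integral over the conducting energies by the product of the two
norms, which is of order $n$. So these energies have measure at most about $1/n$.

There are two difficulties. First, the slope may change as $y\downarrow0$, at heights that
depend on $E$. We therefore run the argument between two arbitrary length scales, with no
loss of a fixed power of either. Second, the test vectors depend on $E$ through a
quasi-momentum. For $\omega=0$ this destroys the Bessel inequality, as it must in the
ballistic regime. For $\omega\ge1$ we show that the inequality survives.

The paper is organized as follows. Section~3 contains resolvent bounds and derives the
other results from Theorem~\ref{cover}. In Section~4 we estimate Bloch waves at complex
phases. Theorem~\ref{cover} is proved in Section~5, and Section~6 lists some open
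questions.

\section{Upper Bounds on the Green Function}

Fix $y_0>0$ such that $V$ is holomorphic near $\{|\Im\theta|\le2y_0\}$. Phases satisfy
$|\Im\theta|\le y_0$, and energies lie in a fixed large disk. The constants $C,c>0$ depend
only on $V$, $\alpha$, and the indicated parameters. We write
$G(z,\theta)=(H_\theta-z)^{-1}$, which is a symmetric matrix. The Roth condition gives
\cite[Chapter~2]{KN}
\begin{equation}\label{roth}
\Big|\sum_{j=0}^{k-1}f(x+j\alpha)-k\int_\T f\Big|\le C_\e k^\e\,\mathrm{Var}f,\qquad
\sum_{0<|l|\le k}\frac1{\|l\alpha\|}\le C_\e k^{1+\e}.
\end{equation}

If $u,v$ are solutions with Wronskian $W(u,v)=u(k+1)v(k)-u(k)v(k+1)$, then
\begin{equation}\label{wr}
u\otimes v-v\otimes u=W(u,v)\,\Omega,\qquad
|W(u,v)|\,\|\Omega\|_I\le2\|u\|_I\|v\|_I,
\end{equation}
where $\|u\|_I$ is the norm in $\ell^2(I)$. Next, suppose that $(H_\theta-z)u=\phi$ in the
interior of $I$. Let $u_0$ be the solution that agrees with $u$ at two given adjacent sites
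of $I$. Variation of constants gives
\begin{equation}\label{voc}
u=u_0+\Omega^\#\phi\quad\text{on }I,
\end{equation}
where $\Omega^\#$ arises from $\Omega|_{I\times I}$ by multiplying the entries by $0$ or
$\pm1$, in a way that depends only on the two sites.

\begin{lemma}\label{basic}
{\rm (a)} If $|z'-z|R_m(z)\le\frac12$, then for $\theta\in\T$ the norms
$\|\Omega(z,\theta)\|_{[0,m)}$ and $\|\Omega(z',\theta)\|_{[0,m)}$ differ by a factor of
at most $2$.\\
{\rm (b)} We have $\|\Omega(z,\theta)\|_{[0,m)}\le e^{Cm|\Im\theta|}R_m(z)$. If
$|\Im\theta|\le c/m$, then $\|\partial_\theta\Omega(z,\theta)\|_{[0,m)}\le CmR_m(z)$.\\
{\rm (c)} For real $E$ we have $r_m(E)\ge m/3$, and
$r_k(E)\ge c_\e km^{-1-\e}R_m(E)$ for $k\ge C_\e m^{1+\e}$.
\end{lemma}

\begin{proof}
By \eqref{voc}, the lower triangular parts satisfy
$\Omega_<(z')=\Omega_<(z)+(z'-z)\Omega_<(z)\Omega_<(z')$. This gives (a). Since $R_m\ge1$
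and the norm is at most $e^{Cm}$ for $|\Im\theta|\le2y_0$, part (b) follows from the three
lines theorem and Cauchy's estimate.

For real $E$ and $\theta$, $\frac12\|\Omega\|_I^2$ is the Gram determinant on $I$ of two
real solutions with Wronskian one. By Minkowski's determinant inequality, $\|\Omega\|_I$
is therefore superadditive in $I$. It equals $\sqrt2$ on two sites, so $r_m\ge m/3$. By
(b), $\|\Omega\|_{[0,m)}\ge R_m/2$ on an arc of length $c/m$. By \eqref{roth}, each
interval of $C_\e m^{1+\e}$ sites thus contains an interval $I$ with
$\|\Omega\|_I\ge R_m/2$. Superadditivity completes the proof.
\end{proof}

The entries of $A_k$ are, up to sign, entries of $\Omega$ on $[-1,k]$. Part (b) and
submultiplicativity show that if $R_m(z)\le2T$ with $T\ge2$, then for all $k\ge0$,
\begin{equation}\label{growth}
\log\|A_k(z,\theta)\|\le C(1+k/m)\log T+Ck|\Im\theta|.
\end{equation}

\begin{lemma}\label{decay}
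Let $E$ and $\theta$ be real, $0<h\le1$, and $h\,r_m(E)\ge1$ for an integer $m$. Then
$u=G(E+ih,\theta)\delta_k$ obeys
$$
\sum_{|n-k|>jm}|u(n)|^2\le e^{-cj}\|u\|^2\qquad\text{for }j=0,1,2,\dots.
$$
\end{lemma}

\begin{proof}
For $a\ge k$ let $t(a)=\sum_{n>a}|u(n)|^2$. Green's formula gives
$h\,t(a)=|\Im u(a+1)\overline{u(a)}|$. Let $a>k$, and let $I$ be the shortest interval
starting at $a$ with $h\|\Omega(E)\|_I\ge1$. Then $|I|\le m$. Also
$h\|\Omega(E)\|_I\le C$, because adding a site changes the norm by a bounded factor. Let
$u_0$ be the solution at energy $E$ that agrees with $u$ at $a$ and $a+1$. By \eqref{voc},
$\|u_0\|_I\le C\|u\|_I$. By \eqref{wr},
$$
2h\,t(a)=|W(u_0,\bar u_0)|\le Ch\|u\|_I^2.
$$
Hence $t(a-1+m)\le C\,(t(a-1)-t(a-1+m))$, and we iterate. The left tail is handled in the
same way.
\end{proof}

The next lemma continues the resolvent to complex phases. A Neumann series would only
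reach $|\Im\theta|\le ch$. When $r_m$, $R_{3m}$, and $1/h$ are comparable, we reach the
much larger width $c/m$.

\begin{lemma}\label{margin}
Let $E$ be real, $m\ge2$ an integer, and $0<h\le1/R_{3m}(E)$. Then
$$
\|G(E+ih,\theta)\|\le\frac2h\qquad\text{if}\quad
|\Im\theta|\le c\,\frac{h\,r_m(E)^2}{m\,R_{3m}(E)}.
$$
\end{lemma}

\begin{proof}
Write $\Omega=\Omega(E,\Re\theta)$, $\Omega'=\Omega(E,\theta)$, and $r=r_m(E)$. Let
$I_j=(jm,(j+1)m]$ and $J_j=I_{j-1}\cup I_j\cup I_{j+1}$. By Lemma~\ref{basic}(b),
$\|\Omega'-\Omega\|_{J_j}\le\delta r$, where $\delta=c'hr\le c'$ and $c'$ is small with
$c$.

As $H_\theta$ is a symmetric matrix, it suffices to rule out a unit vector $u$ with
$\|(H_\theta-E-ih)u\|<h/2$. Given such a vector, put $\phi=(H_\theta-E)u$, so that
$\Im\langle u,\phi\rangle\ge h/2$. The numbers $a_j=\|u\|_{J_j}+h^{-1}\|\phi\|_{J_j}$
satisfy $\sum a_j^2\le C$.

On $J_j$, the antisymmetric matrix $\Omega'$ has rank two, its two nonzero singular values
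are equal, and its range is the space of solutions. So \eqref{voc} can be written as
$u=\Omega'b_j+\Omega'^\#\phi$ with $\|b_j\|\le Ca_j/r$. Define
$u_j=\Omega b_j+\Omega^\#\phi$ on $J_j$. Then
$$
\|u_j-u\|_{J_j}\le C\delta a_j,\qquad (H_{\Re\theta}-E)u_j=\phi
\ \text{ in the interior of }J_j.
$$
With $F_a(v)=\Im v(a+1)\overline{v(a)}$, Green's formula yields
$$
\sum_j\Im\langle u_j,\phi\rangle_{I_j}=\sum_j\big(F_{jm}(u_{j-1})-F_{jm}(u_j)\big).
$$
On $I_{j-1}\cup I_j$, the difference $d=u_{j-1}-u_j$ is a solution at energy $E$ and phase
$\Re\theta$, with norm at most $C\delta(a_{j-1}+a_j)$. The solution $v$ that agrees with
$u_j$ at $jm$ and $jm+1$ has norm at most $Ca_j$ there, by \eqref{voc}. The $j$th term on
the right equals $F_{jm}(v+d)-F_{jm}(v)$. This is a combination of $W(v,\bar d)$,
$W(d,\bar v)$, and $W(d,\bar d)$, so by \eqref{wr} it is at most
$C\delta(a_{j-1}+a_j)^2/r$. We conclude that
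$h/2\le C\delta h+C\delta/r\le Cc'h$, which is false for small $c'$.
\end{proof}

We now assume Theorem~\ref{cover} and deduce the other results.

\begin{proof}[Proof of Theorem~\ref{main}.]
The functional $\tau(Q)=\int_\T\langle\delta_0,Q_\theta\delta_0\rangle\,d\theta$ is a
trace on bounded covariant families. Let $J=i[H,X]$. There is a finite positive measure
$\mathfrak m$ with $\tau(f(H)Jg(H)J)=\int f(x)g(x')\,d\mathfrak m(x,x')$; see \cite{SB}.
Let $T\ge3$. Since $\Delta(T)=\int_0^Te^{itH}Je^{-itH}dt$, the left side of \eqref{diff}
at time $T$ is
$$
\tau(P\Delta(T)^2)=\int_{x\in\Sigma_*}\Big|\int_0^Te^{it(x-x')}dt\Big|^2d\mathfrak m.
$$
With $z=E+i/T$, the integrand is at most
$$
\frac{C}{(x-x')^2+T^{-2}}\le\frac CT\int_{|E-x|\le1/T}\frac{dE}{|x-z|^2|x'-z|^2}.
$$
Because $GJG=i[X,G]$, we obtain
\begin{equation}\label{kubo}
\tau(P\Delta(T)^2)\le\frac CT\int_{\Sigma_*[1/T]}\int_\T
\|XG(z,\theta)\delta_0\|^2\,d\theta\,dE.
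\end{equation}

Given $E\in\Sigma_*[1/T]$, let $n\le2T$ be the largest power of two with $R_n(E)\le T/2$.
By Lemma~\ref{basic}(a), $E\in\cC(n,T)[1/T]$ and $R_n(z)\le T$. By \eqref{growth},
$L(z)\le Cn^{-1}\log T$. The Thouless formula and Harnack's inequality give
$$
\int_\T\|G(z,\theta)\delta_0\|^2d\theta=T\,\frac{\partial L(z)}{\partial\Im z}
\le CT^2L(z)\le\frac{CT^2\log T}n.
$$
Since $R_{2n}(E)>T/2$, Lemma~\ref{basic}(c) gives $r_m(E)\ge T$ for some
$m\le C_\e n^{1+\e}$. Thus $\|XG\delta_0\|\le Cm\|G\delta_0\|$ by Lemma~\ref{decay}. By
Theorem~\ref{cover}, the energies with a given $n$ contribute to \eqref{kubo} at most
$$
\frac{C_\e}T\cdot\frac{T^\e}n\cdot n^{2+2\e}\cdot\frac{T^2\log T}n
\le C_\e T^{1+3\e}\log T.
$$
There are $O(\log T)$ values of $n$, and \eqref{diff} follows.

The increment $\Delta(t'+t)-\Delta(t')=e^{it'H}\Delta(t)e^{-it'H}$ also obeys
\eqref{diff}, since $\tau$ is a trace. For an integer $t\le2^j$, the interval $[0,t]$ is a
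union of at most $j+1$ dyadic intervals. Therefore
$$
\int_\T\max_{t=1,\dots,2^j}\|\Delta_\theta(t)P_\theta\delta_0\|^2d\theta
\le C_\e(j+1)\sum_{i=0}^j2^{j-i}2^{i(1+\e)}\le C_\e2^{j(1+2\e)}.
$$
The second assertion follows from the Borel--Cantelli lemma, the bound $\|J\|\le2$, and
covariance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{small}.]
Let $\delta$ be small, $T=\delta^{-2}$, and $n=\delta^{-1+\e}$. Theorem~\ref{cover} takes
care of the energies with $R_n(E)\le T$. For the others, Lemmas~\ref{basic}(c) and
\ref{decay} give $L(E+i/T)\ge c_\e n^{-1-\e}\ge2\delta$. By the Thouless formula,
$L(E+i/T)-L(E)$ is nonnegative with integral $\pi/T$. So it is at least $\delta$ only on a
set of measure at most $\pi\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dich}.]
If $\Sigma\ne\Sigma_*$, then (A3) provides absolutely continuous spectrum for almost every
$\theta$. The spectral measure of $\delta_0$ then has an absolutely continuous component,
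as one sees by expressing $G(0,0)$ through the two half-line $m$-functions. Now (a)
follows from the Guarneri--Combes--Last bound \cite{G,L}. If $\Sigma=\Sigma_*$, then
$P_\theta=1$, and Theorem~\ref{main} gives
$\|Xe^{-itH_\theta}\delta_0\|^2=O(t^{1+\e})$. This implies (b), by H\"older's inequality
for $p<2$ and by the ballistic bound for $p>2$.
\end{proof}

\section{Bloch Waves at Complex Phases}

We first recall some standard facts. The pair $(z,y)$ is hyperbolic if and only if
$G(z,\theta)$ exists and is bounded on the line $\Im\theta=y$; this is the equivalence of
exponential dichotomy and invertibility \cite{CL}. The unstable and stable directions are
holomorphic in $(z,\theta)$.

Suppose that $(z,y)$ is hyperbolic for $y$ in an open interval and for $z$ in a disk (or
for a single $z$). Holomorphic line bundles on the product of a disk and an annulus are
trivial. So the two directions are spanned by holomorphic periodic vectors
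$v^\pm(z,\theta)$ with $\det(v^+,v^-)=1$. We have $Av^\pm(\theta)=a(\theta)^{\pm1}
v^\pm(\theta+\alpha)$ for a nonvanishing function $a$. Solving a cohomological equation by
Fourier series, we arrange that $a=e^{w(z)-2\pi i\omega\theta}$, with $w$ holomorphic and
$\omega\in\Z$; compare \cite{A1}. Let $B^\pm$ be the first component of $v^\pm$. Then
$$
\psi^\pm(n)=\mu_n^{\pm1}B^\pm(z,\theta+n\alpha),\qquad
\mu_n=\exp\Big(nw(z)-2\pi i\omega\big(n\theta+\tfrac{n(n-1)}2\alpha\big)\Big),
$$
are solutions with Wronskian one, and
\begin{gather}
\Omega=\psi^+\otimes\psi^--\psi^-\otimes\psi^+,\qquad
G(n,k)=-\psi^-(n)\psi^+(k)\quad(n\ge k),\label{bloch}\\
L(z,y)=\Re w(z)+2\pi\omega y,\qquad|\mu_n|=e^{nL(z,\Im\theta)}.\label{affine}
\end{gather}
Let $\|\cdot\|_y$ and $\langle\cdot,\cdot\rangle_y$ refer to $L^2$ of the line
$\Im\theta=y$ modulo $\Z$. Put
\begin{gather*}
\Gamma(z,\theta)=\|v^+\|\,\|v^-\|,\qquad N(z,y)=\|B^+\|_y\|B^-\|_y,\\
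S(z,y)=\sup_{\Im\theta=y}|B^+|\cdot\sup_{\Im\theta=y}|B^-|.
\end{gather*}
Thus $1/\Gamma$ is the sine of the angle between the two directions, and $\log\Gamma\ge0$
is subharmonic. The Wronskian and \eqref{bloch} show that $\Gamma\le C(1+\|G\|)$ and
$N\ge c$. Our goal is a sharp estimate for $N$. We first bound $\Gamma$ and $S$ crudely.

\begin{lemma}\label{sup}
Suppose that $(z,y')$ is hyperbolic for $|y'-y|\le d\le1$, and that on these lines
$\log\Gamma\le a$ and $\log\|A_k\|\le a+\gamma k$ for all $k$. Then for $0<\e<1$,
$$
\log S(z,y)\le C_\e(a+\gamma d^{-1-\e}).
$$
\end{lemma}

\begin{proof}
The functions $u^\pm=\log\|v^\pm\|$ are subharmonic, and $0\le u^++u^-\le a$. Let $U$ be
the harmonic function on the annulus with boundary values $u^+$. The maximum principle
gives $u^+\le U$ and $u^-\le a-U$, so that $0\le U-u^+\le a$. Since
$A_kv^+(\theta)=\mu_kv^+(\theta+k\alpha)$ and $\|A_k^{-1}\|=\|A_k\|$,
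$$
|U(\theta+k\alpha)-U(\theta)|\le2a+2\gamma k.
$$
Subtract from $U$ its mean over each line. The result $U_0$ is harmonic. Let $\Phi(s)$ be
the maximum of $|U_0|$ on $|\Im\theta-y|\le s$. For $s<s'\le d$, the gradient of $U_0$ is
at most $C\Phi(s')/(s'-s)$ there. Average $U_0$ over $\lceil C_\e(s'-s)^{-1-\e}\rceil$
consecutive points of an orbit and use \eqref{roth}. This gives
$$
\Phi(s)\le\tfrac18\Phi(s')+2a+C_\e\gamma(s'-s)^{-1-\e}.
$$
Iterating along $s_j=(1-2^{-j})d$, we get $\Phi(0)\le C_\e(a+\gamma d^{-1-\e})$. The
oscillations of $u^\pm$ on the line $\Im\theta=y$ obey the same bound, and the lemma
follows from $u^++u^-\le a$.
\end{proof}

From now on $T\to\infty$. A quantity is \textit{negligible} if it is $O(T^{-j})$ for
every $j$. The next lemma is a form of (A2) at a small height, with a bound on the angle
at nearly the optimal length scale. The use of zero counting together with products of
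large matrices goes back to Goldstein and Schlag \cite{GS}; see also \cite{A1,HS}.

\begin{lemma}\label{angle}
Fix $s,\e>0$ and let $y=T^{-s}$. If $T$ is large and $E\in\cC(T^{s+\e},T)$, then there is
$y_*\in[y,2y]$ such that $(E,y_*)$ is hyperbolic and $\log\Gamma\le T^\e$ on the line
$\Im\theta=y_*$.
\end{lemma}

\begin{proof}
Let $u_k=\log\|A_k(E,\cdot)\|$, and let $kL_k(y')$ be its mean over $\Im\theta=y'$. The
functions $L_k$ are convex and uniformly Lipschitz, and $L_k(y')\ge2\pi y'$ by
\eqref{acc}. By \eqref{growth}, $0\le u_k\le C\log T+Cky$ for $|\Im\theta|\le4y$. We fix
below a small constant $\varkappa$ and then a large integer $j_0$. By the Roth condition
we can choose continued fraction denominators $q_0<\dots<q_{j_0}$ of $\alpha$ in
$[T^{s+\e/4},T^{s+\e/2}]$ whose consecutive ratios tend to infinity with $T$.

Let $p<q$ be two consecutive members of this list. We claim that
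\begin{equation}\label{upper}
u_k(\theta)\le kL_p(\Im\theta)+o(qy)\qquad\text{for }k\le q,\quad y/2\le\Im\theta\le3y.
\end{equation}
Cutting $[0,k)$ into blocks of length $p$ in all possible ways gives
$u_k(\theta)\le p^{-1}\sum_{j<k}u_p(\theta+j\alpha)+Cpy$. By subharmonicity we may replace
$u_p$ by its convolution with a radial bump of radius $y/\log T$. This function has
gradient $O(p\log T)$, and its means are $pL_p+o(py)$. Now \eqref{upper} follows from
\eqref{roth}.

In particular, $L_q\le L_p+o(y)$. The integrals of the $L_{q_j}$ over $[y,2y]$ lie in
$[0,Cy^2]$, so we can choose $p,q$ with $\int_y^{2y}(L_p-L_q)\le Cy^2/j_0$. With
$d=\varkappa y$, the second difference of $L_p$ with step $2d$ is nonnegative and has
integral at most $Cd^2$ over $[y,2y]$. Hence there is $y_*\in[y,2y]$ such that, with
$\gamma=L_p(y_*)\ge2\pi y$,
$$
\gamma-L_q(y_*)\le Cy/j_0,\qquad L_p(y_*+2d)+L_p(y_*-2d)-2\gamma\le C\varkappa d.
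$$
Averaging over the unit sphere of $\C^4$, we find a linear combination $f$ of the entries
of $A_q$ with $|f|\le2\|A_q\|$ and
\begin{equation}\label{mean}
\int_\T\log|f(x+iy_*)|\,dx\ge qL_q(y_*)-C\ge q\gamma-Cqy/j_0.
\end{equation}
By Jensen's formula and \eqref{upper}, the number $Z$ of zeros of $f$ modulo $\Z$ in
$|\Im\theta-y_*|\le d$ satisfies $2\pi dZ\le Cq(\varkappa d+y/j_0)$. So $Z\le q/2$ if
$\varkappa$ is small and $j_0$ is large.

Let $n=\lfloor q/10\rfloor$. We show that $u_{2n}\ge1.9n\gamma$ everywhere on the line
$\Im\theta=y_*$. If this fails at $\theta_*$, then submultiplicativity and \eqref{upper}
give
$$
\log|f(\theta_*-j\alpha)|\le q\gamma-qy/20\qquad\text{for }0\le j\le q-2n.
$$
The open disks of radius $1/(4q)$ about these points are disjoint modulo $\Z$, because $q$
is a denominator. At least $0.3q$ of them contain no zero of $f$. By \eqref{upper},
$g=q\gamma+qy/j_0-\log|f|$ is positive on the line and on these disks. By Harnack's
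inequality, $g\ge qy/60$ on the middle half of each zero-free disk. So the mean of $g$
over the line is at least $cqy$. This contradicts \eqref{mean} if $j_0$ is large.

Now let $M_j=A_n(\theta+jn\alpha)$ with $\Im\theta=y_*$. We know that
$\|M_j\|\le e^{1.01n\gamma}$ and $\|M_jM_{j-1}\|\ge e^{1.9n\gamma}$, hence
$\|M_j\|\ge e^{0.89n\gamma}$. Let $e_j^+$ be the image under $M_{j-1}$ of its most expanded
direction, and let $e_j^-$ be the most contracted direction of $M_j$. Measure distances
between directions by the sine of the angle. The singular value decomposition shows that
$e_j^+$ and $e_j^-$ are at distance at least $4b$, where $b=\frac18e^{-0.12n\gamma}$.
Since $\|M_j\|^{-2}\le b^2$, the matrix $M_j$ maps the complement of the $b$-neighborhood
of $e_j^-$ into the $b$-neighborhood of $e_{j+1}^+$, and it expands those vectors by at
least $b\|M_j\|\ge2$. The same holds for the inverses with the roles of $e^\pm$ exchanged.
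Thus $(E,y_*)$ is hyperbolic, and the invariant directions lie within $b$ of $e_0^\pm$.
We conclude that $\log\Gamma\le\log(1/b)\le Cqy\le T^\e$.
\end{proof}

For the rest of this section fix $\eta>0$, let $1/T\le y\le y_0T^{-\eta}$, and put
$D=\lceil T^\eta/y\rceil$. We say that a function $F$ on $\T$ is \textit{concentrated} on
an interval if the sum of $|\hat F(j)|/\|F\|_2$ over all $j$ outside this interval is
negligible. Suppose that $F_1,F_2$ are concentrated on a common interval of length
$2T^{\eta/2}/y$. Let $I\subset\Z$ be an interval with $D\le|I|\le TD$, and let $\xi$ be
real with $|\xi||I|\le1$. Then, uniformly in $x$,
\begin{equation}\label{sample}
\frac{\sum_{n\in I}e^{n\xi}(\bar F_1F_2)(x+n\alpha)}{\sum_{n\in I}e^{n\xi}}
=\langle F_1,F_2\rangle+o\Big(\frac D{|I|}\Big)\|F_1\|_2\|F_2\|_2.
\end{equation}
Indeed, the Fourier coefficients of $\bar F_1F_2$ are at most $\|F_1\|_2\|F_2\|_2$, the
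averaging multiplies the $l$th one by $O(1/(|I|\,\|l\alpha\|))$, and \eqref{roth} applies.

\begin{lemma}\label{sharp}
Suppose that $(z,y')$ is hyperbolic and $\log S(z,y')\le T^{o(1)}$ for
$y/2\le y'\le T^\eta y$. Suppose also that $\omega\ge1$ and $|\Re w(z)|\le1/D$. Then:\\
{\rm (a)} Each of $B^\pm(z,\cdot+iy)$ is concentrated on an interval of length
$T^{\eta/2}/y$.\\
{\rm (b)} For $\Im\theta=y$, we have $c\|G(z,\theta)\|\le DN(z,y)\le CR_{3D}(z)$.\\
{\rm (c)} If $z$ is real, then $R_{1/y}(z)\le CDN(z,y)$.
\end{lemma}

\begin{proof}
The two ratios $\|B^\pm\|_{y/2}\|B^\pm\|_{3y/2}/\|B^\pm\|_y^2$ are at least one by the
Cauchy--Schwarz inequality. Their product is at most $\exp T^{o(1)}$, since $c\le N\le S$.
So each of them obeys this bound. The Fourier coefficients $b_j$ of $B^\pm(z,\cdot+iy)$
satisfy $|b_j|\le e^{-\pi yj}\|B^\pm\|_{y/2}$ and $|b_j|\le e^{\pi yj}\|B^\pm\|_{3y/2}$.
If the two bounds agree at $j=j_*\in\R$, then
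$|b_j|\le\exp(T^{o(1)}-\pi y|j-j_*|)\|B^\pm\|_y$. This proves (a). By \eqref{sample},
\begin{equation}\label{equi}
\sum_{n=0}^{D-1}|B^\pm(z,\theta+n\alpha)|^2=(1+o(1))\,D\,\|B^\pm\|_y^2
\qquad\text{for }\Im\theta=y.
\end{equation}

Cut $G$ into blocks of size $D\times D$. Since $L(z,y)\ge y$, \eqref{bloch} and
\eqref{equi} bound the norm of a block at distance $j$ from the diagonal by
$Ce^{-j}DN(z,y)$. This gives the first inequality in (b). For the second, consider the
holomorphic matrix function
$$
\Phi(\theta)=\big(\mu_n^{-1}\mu_k\,\Omega(n,k)\big)_{2D\le n<3D,\ 0\le k<D}.
$$
Its Hilbert--Schmidt norm is at most $e^3R_{3D}(z)$ for real $\theta$. By \eqref{bloch} it
is at most $\exp T^{o(1)}$ for $\Im\theta=T^\eta y$. By the three lines theorem it is at
most $CR_{3D}(z)$ for $\Im\theta=y$. On that line the entries are
$B^+(\theta+n\alpha)B^-(\theta+k\alpha)$ up to a negligible error, so \eqref{equi}
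completes the proof of (b).

For real $z$, the maximum principle bounds $R_{1/y}(z)$ by the maximum of
$\|\Omega\|_{[0,1/y)}$ on $\Im\theta=y$. There $|\mu_n/\mu_k|\le C$, because $\omega\le C$.
So (c) follows from \eqref{bloch} and \eqref{equi}.
\end{proof}

\section{The Set of Conducting Energies}

The following proposition is the main step. It says that if the length scale grows by a
factor $T^{K\eta}$, then the conducting set shrinks by almost the same factor.

\begin{prop}\label{step}
For every $\nu\ge1$ there is $C_0$ with the following property. Fix $0<\delta<s$, an
integer $K\ge C_0$, and $0<\eta\le\delta/(10K^2)$. Let $T$ be sufficiently large. Suppose
that $\ell>0$ and $\cE\subset\cC(T^{s+2\delta},T)$ are such that, for all $E\in\cE$,
\begin{itemize}
\item[{\rm (i)}] $L(E,\cdot)$ is affine on $[T^{-s-\delta},T^{-s+\delta}]$;
\item[{\rm (ii)}] $T^{-\eta}\le\ell\,T^{-\nu j\eta}R_{T^{s+j\eta}}(E)\le T^\eta$ for
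$j=-1,0,\dots,K+2$.
\end{itemize}
Then, with $\ell'=\ell\,T^{-\nu K\eta}$, we have
$|\cE[\ell']|\le T^{(C_0-K)\eta}\,|\cE[\ell]|$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{cover}.]
If the theorem fails, there are $\e>0$ and sequences $T\to\infty$ and $n=T^{\sigma+o(1)}$
with $|\cC(n,T)[1/T]|\ge T^\e/n$. Here $\e\le\sigma\le1$, since $R_n\ge n/3$. For rational
$s\in(0,\sigma)$ and $E\in\cC(n,T)$, consider the number
$\log R_{T^s}(E)/\log T\in[0,1]$ and the right slope of $L(E,\cdot)$ at $T^{-s}$. By (A1)
and convexity, the slope takes its values in a fixed finite set.

Enumerate these rationals. Partition $\cC(n,T)$ according to both quantities at the first
$j$ of them, rounded to precision $1/j$. Let $j\to\infty$ so slowly that there are
$T^{o(1)}$ classes. Some class $\cE_T$ satisfies $|\cE_T[1/T]|\ge T^{\e-\sigma-o(1)}$.
Along a diagonal subsequence, for each rational $s$, the first quantity converges uniformly
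on $\cE_T$ to a number $\rho(s)$, and the second is eventually equal to a constant. Both
limits are monotone in $s$, and we extend them monotonically to $(0,\sigma)$.

The function
$$
\Lambda(x)=\limsup_{T\to\infty}\frac{\log|\cE_T[T^{-x}]|}{\log T},\qquad x\ge0,
$$
is nonincreasing and $1$-Lipschitz. On $[0,1]$ its values lie in $[\e-\sigma,0]$. For
almost every $s$, the limiting slope is constant near $s$ and $\nu=\rho'(s)$ exists.
Lemma~\ref{basic}(c) shows that $\nu\ge1$. Fix such an $s$, a small $\delta$, and any
$K\ge C_0$. For all sufficiently small $\eta$, the hypotheses of Proposition~\ref{step}
then hold for $\cE_T$ and $\ell=T^{-\rho(s)}$ when $T$ is large. (For (ii), enclose
$s+j\eta$ between nearby rationals.) It follows that
$$
\Lambda(\rho(s+K\eta))\le\Lambda(\rho(s))-(K-C_0-1)\eta.
$$
As $K$ is arbitrary, the nonincreasing function $\Lambda\circ\rho$ has derivative at most
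$-1$ almost everywhere. So it drops by at least $\sigma$ on $(0,\sigma)$. But its values
lie in $[\e-\sigma,0]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}.]
We write $a\lessapprox b$ if $a\le T^{C\eta}b$ for large $T$, and $a\approx b$ if also
$b\lessapprox a$. In every factor $T^{C\eta}$, the constant $C$ depends only on $\nu$. In
particular, such factors are small compared with $T^{K\eta}$ once $C_0$ is large. Put
$$
m=\lceil T^s\rceil,\qquad y=1/m,\qquad M=\lceil T^{s+K\eta}\rceil,\qquad
\cN=1/(m\ell).
$$
By (ii) and Lemma~\ref{basic}(c), every $E\in\cE$ satisfies
\begin{equation}\label{scales}
\begin{aligned}
r_k(E)\approx R_k(E)&\approx1/\ell&&\text{for }m\le k\le T^{s+2\eta},\\
r_k(E)\approx R_k(E)&\approx1/\ell'&&\text{for }M\le k\le T^{s+(K+2)\eta}.
\end{aligned}
\end{equation}
By Lemma~\ref{basic}(a), the quantities in the first line change by at most a factor $2$
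within a complex distance $d_0\approx\ell$ of $E$. Those in the second line do so within a
distance $\ell''\approx\ell'$. We take $d_0\le\ell$ and $\ell''\le\ell'$.

We will find $h\approx\ell$, $h\le\ell$, such that for every $E_0\in\cE$,
\begin{equation}\label{goal}
|\cF|\lessapprox T^{-K\eta}\ell,\qquad\text{where }\cF=\cE[\ell'']\cap[E_0-h,E_0+h].
\end{equation}
This suffices. A maximal $h/2$-separated subset of $\cE$ has at most $C|\cE[\ell]|/h$
points $E_0$, the corresponding sets $\cF$ cover $\cE[\ell'']$, and
$|\cE[\ell']|\lessapprox|\cE[\ell'']|$. So fix $E_0\in\cE$.

\medskip\noindent\textit{Step 1: A holomorphic family of Bloch waves.}
By (i), \eqref{acc}, and (A2), $(E_0,y')$ is hyperbolic for
$T^{-s-\delta}<y'<T^{-s+\delta}$, with $\omega\ge1$. On these lines \eqref{growth} gives
$\log\|A_k\|\le C\log T+Cky'$, and so $0\le L\le Cy'$. Letting
$y'\downarrow T^{-s-\delta}$ in \eqref{affine}, we find
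\begin{equation}\label{flat0}
|\Re w(E_0)|\le CT^{-\delta}y.
\end{equation}
Apply Lemma~\ref{angle} with the exponents $s\pm\delta/2$ and arbitrarily small $\e$. The
maximum principle gives $\log\Gamma\le T^{o(1)}$ between the two resulting lines. Then
Lemma~\ref{sup}, with $d=y'/2$, gives $\log S(E_0,y')\le T^{o(1)}$ for
$y/10\le y'\le5T^{2\eta}y$. By Lemma~\ref{sharp}(b) and \eqref{scales},
$$
\|G(E_0,\theta)\|\lessapprox1/\ell\qquad\text{for }y/5\le\Im\theta\le5T^\eta y.
$$

After decreasing $d_0\approx\ell$, a Neumann series extends this bound to all $z$ with
$|z-E_0|<d_0$. We thus have $B^\pm(z,\theta)$ and $w(z)$, holomorphic on the product of
this disk and this annulus. There $\Gamma\le C(1+\|G\|)$ is bounded by a power of $T$, and
$\log\|A_k\|\le C\log T+Ck\Im\theta$ by \eqref{growth}. Lemma~\ref{sup} gives
$\log S(z,y')\le T^{o(1)}$ for $y/2\le y'\le2T^\eta y$. Moreover, $|\Re w|\le Cy$ by
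\eqref{affine}, and therefore
\begin{equation}\label{wprime}
|w'(z)|\le Cy/d_0\qquad\text{for }|z-E_0|\le d_0/2.
\end{equation}
By \eqref{flat0} and \eqref{wprime}, Lemma~\ref{sharp} applies at the heights $y$ and $2y$
whenever $|z-E_0|\le T^{-2\eta}d_0$. It yields
\begin{equation}\label{norms}
N(E_0,y)\approx\cN,\qquad N(z,y)\lessapprox\cN,\qquad N(E_0,2y)\lessapprox\cN.
\end{equation}
The holomorphic function
$$
\Theta(z)=\langle B^+(E_0),B^+(z)\rangle_y\,\langle B^-(E_0),B^-(z)\rangle_y
$$
therefore satisfies $|\Theta|\lessapprox\cN^2\approx\Theta(E_0)$. By Cauchy's estimate
there is $d_1\approx\ell$, $d_1\le T^{-3\eta}d_0$, such that
\begin{equation}\label{overlap}
|\Theta(z)|\approx\cN^2\qquad\text{for }|z-E_0|\le2d_1.
\end{equation}
We set $h=T^{-\eta}d_1$.

\medskip\noindent\textit{Step 2: The real part of $w$.}
Write $w=\xi+i\kappa$, where $\xi$ and $\kappa$ are holomorphic and real on the real axis.
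By \eqref{flat0} and \eqref{wprime}, $|\xi|\le Cy$ for $|z-E_0|\le d_0/2$. The proof of
\eqref{flat0} shows that $|\xi|\le CT^{-\delta}y$ at every point of
$\cE\cap[E_0-d_1,E_0+d_1]$. If this set can be covered by $K$ intervals of length
$2T^{-K\eta}d_1$, then \eqref{goal} holds, since $\ell''\le T^{-K\eta}\ell$. Otherwise it
contains $K+1$ points at mutual distances at least $T^{-K\eta}d_1$. Lagrange interpolation
at these points, with Hermite's formula for the remainder, gives
\begin{equation}\label{flat}
|\xi(z)|\le C_K\big(T^{K^2\eta-\delta}+(d_1/d_0)^{K+1}\big)y\le\frac1{3M}
\qquad\text{for }|z-E_0|\le2d_1.
\end{equation}
We assume \eqref{flat} from now on.

\medskip\noindent\textit{Step 3: Test vectors.}
The functions $f^\pm(\theta)=\overline{B^\pm(E_0,\bar\theta+2iy)}$ are holomorphic near
the strip $0\le\Im\theta\le y$. On its upper boundary they equal
$\overline{B^\pm(E_0,\theta)}$. Let $I^+=[2M,3M)$ and $I^-=[0,M)$. For $E\in\cF$ define
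$$
g^\pm(n)=\big(e^{-n\xi(E)}\mu_n\big)^{\mp1}f^\pm(\theta+n\alpha)\,\chi_{I^\pm}(n).
$$
For real $\theta$ we have
\begin{equation}\label{gform}
g^\pm=e^{\mp i\kappa(E)X}\phi^\pm_\theta,\qquad
\int_\T\|\phi_\theta^\pm\|^2d\theta=M\,\|B^\pm(E_0)\|_{2y}^2,
\end{equation}
where $\phi^\pm_\theta$ does not depend on $E$. With $u\cdot v=\sum u(n)v(n)$, we claim
that
\begin{equation}\label{lower}
\Big|\int_\T g^+\cdot\Omega(E,\theta)g^-\,d\theta\Big|\gtrapprox M^2\cN^2.
\end{equation}
The integrand is periodic and holomorphic, so we move the contour to $\Im\theta=y$ and
insert \eqref{bloch}. The term $\psi^-\otimes\psi^+$ contributes at most
$CM^2e^{-My}S(E_0,y)S(E,y)$, which is negligible. The term $\psi^+\otimes\psi^-$
contributes the integral of
$$
\prod_\pm\ \sum_{n\in I^\pm}e^{\pm n\xi(E)}
\big(\overline{B^\pm(E_0)}\,B^\pm(E)\big)(\theta+n\alpha).
$$
By \eqref{norms} and \eqref{overlap}, for each sign,
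$$
|\langle B^\pm(E_0),B^\pm(E)\rangle_y|\gtrapprox\|B^\pm(E_0)\|_y\|B^\pm(E)\|_y.
$$
So the intervals of concentration of $B^\pm(E_0)$ and $B^\pm(E)$, given by
Lemma~\ref{sharp}(a), must intersect. Hence \eqref{sample} applies, with a relative error
$\lessapprox T^{-K\eta}$. By \eqref{flat}, the product equals $(1+o(1))\Theta(E)$ times a
positive number of order $M^2$ that does not depend on $\theta$. This proves \eqref{lower}.

\medskip\noindent\textit{Step 4: From $\Omega$ to the resolvent.}
From now on $\theta$ is real. Choose $h'\approx\ell'$ with $h'r_M(E)\ge1$ for all
$E\in\cF$, and write $G=G(E+ih',\theta)$. Let $I=[-T^\eta M,T^\eta M]$, and let $u$ be a
solution at energy $E$. Then
$$
(H_\theta-E-ih')\chi_Iu=-ih'\chi_Iu+b,
$$
where $b$ is supported next to the endpoints of $I$ and $\|b\|\le C\|u\|_I$. Apply $G$ and
pair with $g^\pm$. By Lemma~\ref{decay}, $b$ contributes a negligible multiple of
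$\|g^\pm\|\|u\|_I$. Since $\|Gg^\pm\|\ge c\|g^\pm\|$, we obtain
$|g^\pm\cdot u|\le2h'\|Gg^\pm\|\,\|u\|_I$. Use this in \eqref{wr} for two solutions that
are orthonormal on $I$. As $h'\|\Omega\|_I\lessapprox1$ by \eqref{scales},
\begin{equation}\label{shnol}
|g^+\cdot\Omega g^-|\lessapprox h'\,\|Gg^+\|\,\|Gg^-\|.
\end{equation}

\medskip\noindent\textit{Step 5: The Bessel inequality.}
Let $\varphi(z)=\exp(-\cosh((z-E_0)/h))$. For either sign, consider the nonnegative
quadratic form
$$
Q(\phi)=\int_{E_0-d_1}^{E_0+d_1}\varphi(E)\,h'\,
\|G(E+ih',\theta)\,e^{\pm i\kappa(E)X}\phi\|^2\,dE.
$$
We claim that if $\phi$ is supported in an interval of $M$ sites, then
\begin{equation}\label{bessel}
Q(\phi)\lessapprox\|\phi\|^2.
\end{equation}

Suppose first that $\phi$ is supported in $[n_0,n_0+m)$. We may replace $X$ by $X-n_0$ and
absorb $e^{\pm i\kappa(E_0)(X-n_0)}$ into $\phi$. By \eqref{wprime},
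$m|\kappa(E)-\kappa(E_0)|\le1$. Expand the remaining exponential in a power series, and
apply to each term the identity $\int_\R h'\|G(E+ih')v\|^2dE=\pi\|v\|^2$. This gives
$Q(\phi)\le C\|\phi\|^2$. A general $\phi$ splits into such pieces. So \eqref{bessel}
follows once the matrix elements of $Q$ are negligible for
$T^{C\eta}m\le|n-k|\le M$. Since $h'G^*G=\Im G$, it is enough to show this for
\begin{equation}\label{element}
\int_{E_0-d_1}^{E_0+d_1}\varphi(E)\,e^{\pm i(n-k)\kappa(E)}\,G(E+ih',\theta)(n,k)\,dE.
\end{equation}

Move the contour to $\Im z=h$. On the two vertical segments,
$|\varphi|\le\exp(-\frac12\cosh T^\eta)$, and the other factors are at most $e^{CMy}/h'$.
These segments are therefore negligible. Let $z$ lie on the horizontal segment, and put
$\zeta=z+ih'$. By Lemma~\ref{margin} and \eqref{scales}, there is $Y\approx y$, $Y\le y$,
such that $\|G(\zeta,\theta')\|\le2/h$ for $|\Im\theta'|\le Y$. So $(\zeta,y')$ is
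hyperbolic for $|y'|\le Y$. Apply Lemma~\ref{sup} and \eqref{bloch} to this strip, with
$a=C\log T$ and $\gamma=Cy$. We get
\begin{equation}\label{rate}
|G(\zeta,\theta)(n,k)|\le\exp\big(T^{C\eta}-L(\zeta)|n-k|\big).
\end{equation}

The slope of $L(\zeta,\cdot)$ at $0$ is locally constant for $\zeta$ in the upper
half-plane, and it vanishes for large $|\zeta|$. Hence $L(\zeta,\cdot)$ is constant on
$[-Y,Y]$. A convex function lies above the extension of each of its affine pieces. Taking
the piece \eqref{affine} from Step~1, where $\omega\ge1$, we find
\begin{align*}
L(\zeta)&=L(\zeta,Y)\ge\Re w(\zeta)+2\pi Y,\\
L(\zeta)&=L(\bar\zeta,Y)\ge\Re w(\bar\zeta)+2\pi Y.
\end{align*}
The two real parts are $\Re\xi(\zeta)\mp\Im\kappa(\zeta)$. By \eqref{flat} and
\eqref{wprime}, both $|\xi(\zeta)|$ and $|\kappa(\zeta)-\kappa(z)|$ are
$\lessapprox T^{-K\eta}y$, hence at most $Y$. Therefore
$$
L(\zeta)\ge|\Im\kappa(z)|+Y.
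$$
By \eqref{rate}, the integrand of \eqref{element} is at most
$\exp(T^{C\eta}-Y|n-k|)$ on the horizontal segment. This is negligible for
$|n-k|\ge T^{C'\eta}m$, which proves \eqref{bessel}.

\medskip

Finally, integrate \eqref{lower} over $\cF$, where $\varphi\ge e^{-2}$. Using
\eqref{shnol}, the Cauchy--Schwarz inequality, \eqref{bessel}, \eqref{gform}, and
\eqref{norms}, we obtain
$$
|\cF|\,M^2\cN^2\lessapprox\int_\T\int_\cF h'\|Gg^+\|\,\|Gg^-\|\,dE\,d\theta
\lessapprox MN(E_0,2y)\lessapprox M\cN.
$$
Thus $|\cF|\lessapprox1/(M\cN)=m\ell/M$, which is \eqref{goal}.
\end{proof}

\section{Concluding Remarks}

The diffusive bound was obtained from two properties: the integrality of the acceleration
and the fact that it does not vanish on $\Sigma_*$. Analyticity ensures that the slope of
$L(E,\cdot)$ changes only boundedly many times. We do not know whether the gap in
Theorem~\ref{dich} persists for $C^\infty$ potentials.

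Our bounds hold on average and for almost every phase, and they say nothing about
exceptional phases. The constants $C_\e$ come from an argument by contradiction and are
not explicit. For the almost Mathieu operator and almost every frequency, the factor $t^\e$
can be replaced by a power of $\log t$ \cite{LY}. It would be interesting to know whether
this is true in general.

Theorem~\ref{main} leaves out the absolutely continuous subspace, where the motion is
ballistic. It is natural to ask whether the correction to ballistic motion is again at most
diffusive, that is, whether $\Delta_\theta(t)$ differs from $t$ times the asymptotic
velocity by $O(t^{1/2+\e})$ in the mean square sense.

\end{document}
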